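# The maximum of a branching Gaussian process: fluctuations and limit laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rightmost particle of a binary branching Gaussian process with arbitrary memory. With no assumption on the covariance, we determine the variance of the maximum up to universal constants and find all possible limit laws. The limit depends only on the covariance near time zero and on one further number $b$. It is a randomly shifted Gumbel law if $b>0$. If $b=0$, the maximum freezes: under the natural coupling it converges in probability. For branching fractional Brownian motion we expand the maximum down to its fluctuations for every $H\neq1/2$, with transitions at $H=1/6$ and $H=5/6$. For the fractional Ornstein–Uhlenbeck process we find a freezing transition at $H=3/4$.

## 1. Introduction

### 1.1 The model

Start with one particle, and let each particle split into two at rate $1/2$. Other rates follow by a change of time. Let $\mathcal N_s$ be the set of particles alive at time $s$, and let $W_i$ be the ancestral paths of a standard branching Brownian motion (BBM) on this tree.

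Following Adler and Samorodnitsky [1], Kouritzin, Lê and Sezer [15] introduce memory by placing particle $i\in\mathcal N_t$ at
$$\xi_i(t)=\int_0^tK(t,s)\,dW_i(s).$$
They prove laws of large numbers for the bulk of the population. For fractional Brownian motion their limit does not depend on the Hurst parameter. We study the front $M_t=\max_i\xi_i(t)$, where the memory is visible.

For fixed $t$, the law of $(\xi_i(t))$ depends on $K$ only through $A(s)=\int_0^sK(t,r)^2dr$. We allow more general functions. A *profile* is a nonnegative, nondecreasing, right-continuous function $A$ on $[0,T]$ or $[0,\infty)$. Let the particles move with independent centred Gaussian increments, so that the position $X_i(s)$ has variance $A(s)$. Given the tree, $\operatorname{Cov}(X_i(T),X_j(T))$ is then the value of $A$ at the time when $i$ and $j$ split. Put
$$M(A,T)=\max_{i\in\mathcal N_T}X_i(T).$$

### 1.2 Previous results

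* For $A(s)=s$, the variable $M-T+\frac32\log T$ converges in law (Bramson [8]), and the limit is a randomly shifted Gumbel law (Lalley and Sellke [16]).
* For variable-speed BBM, $A(s)=T\mathcal A(s/T)$, the first order goes back to Bovier and Kurkova [7]. Limit laws are known for particular shapes of $\mathcal A$: two speeds [4], functions below the diagonal [5], smooth strictly concave functions (Maillard and Zeitouni [17]), and certain perturbations of the identity [2, 6].
* For inhomogeneous branching random walks, tightness is known under uniform tail assumptions on the steps [11], and with explicit centring for finitely many speeds [18, 19].
* For $A'(s)=(1+s)^{-2\gamma}$, Xie [21] proved tightness and found the centring, whose second term has a transition at $\gamma=1/3$. The existence of a limit law is left open there.
* For a version of branching fractional Brownian motion with $H>1/2$, González Casanova and Igelbrink [12] found the first order $ct^{H+1/2}$.

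To my knowledge, neither the size of the fluctuations nor their limit law was known for general profiles, or for the fractional examples of [15].

### 1.3 General results

Write $U^\circ=U-\mathbb EU$, and similarly $\mu^\circ$ for laws. The variables $G,L,\mathcal E$ are standard Gumbel, logistic and exponential, independent of everything else.

**Theorem 1 (size of the fluctuations).** *There is a universal $c>0$ such that for every $T$ and every profile $A\not\equiv0$ on $[0,T]$, the maximum $M=M(A,T)$ satisfies*
$$\operatorname{Var}M\ge c\rho^2,\qquad \mathbb E\,e^{c|M^\circ|/\rho}\le2,\qquad\text{where }\ \rho^2=\sup_{0\le s\le T}\frac{A(s)}{1+s}.$$

Thus, for every kernel,
$$\operatorname{Var}M_t\asymp\sup_{s\le t}\frac1{1+s}\int_0^sK(t,r)^2dr .$$

Let $A_n$ be profiles on $[0,T_n]$ with $T_n\to\infty$. We write $(A_n,T_n)\to(A,b)$, where $A$ is a profile on $[0,\infty)$ and $0\le b<\infty$, if $A_n(s)\to A(s)$ at every continuity point $s>0$ of $A$ and
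$$\lim_{r\to\infty}\liminf_{n}\sup_{r\le s\le T_n}\frac{A_n(s)}s=\lim_{r\to\infty}\limsup_{n}\sup_{r\le s\le T_n}\frac{A_n(s)}s=b^2 .$$
Let $Z(A)$ be the limit of the additive martingale
$$Z_r(A)=\sum_{i\in\mathcal N_r}e^{X_i(r)-A(r)/2-r/2}.$$

**Theorem 2 (limit laws).** *Suppose that $(A_n,T_n)\to(A,b)$, and put $M_n=M(A_n,T_n)$.*

*(a) $M_n^\circ$ converges in law, with all moments, to a law $\nu_{A,b}$ that depends only on $(A,b)$. It is the limit of the centred law of $\max_{i\in\mathcal N_r}(X_i(r)+bL_i)$ as $r\to\infty$ through continuity points of $A$. Here $X$ has profile $A$ and the $L_i$ are independent copies of $L$.*

*(b) If $b>0$, then $\nu_{A,b}$ is the law of $Y+bG$ for some $Y$ independent of $G$. If $b^2>\limsup_{s\to\infty}A(s)/s$, one can take $Y=b\log Z(A/b^2)+\mathrm{const}$.*

*(c) Let $b=0$. Suppose that $M_n=\max_i\int_0^{T_n}\sigma_n\,dW_i$ for a single BBM, with $A_n(s)=\int_0^s\sigma_n^2$ and $\sigma_n\to\sigma$ in $L^2_{\rm loc}[0,\infty)$. Then $M_n^\circ$ converges in every $L^p$, $p<\infty$, to a random variable $Y[\sigma]$ that depends only on $\sigma$ and the BBM.*

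This is a complete classification. Take any sequence of nonzero profiles with $T_n\to\infty$, and divide $A_n$ by $\rho_n^2$. Then $A_n(s)\le1+s$, so Helly's theorem and a diagonal argument give a subsequence converging to some $(A,b)$. The limit law is nondegenerate by Theorem 1. Conversely, every pair with $\limsup A(s)/s\le b^2$ occurs: take $A_n=A$ on $[0,n)$ and $A_n(n)=\max(A(n),b^2n)$.

Part (c), with $\sigma_n(s)=(1+s)^{-\gamma}$, shows that the mean-centred maximum in Xie's model converges, even in $L^p$. Parts (a) and (b) cover variable-speed BBM with no assumption on the shape.

**Corollary 3.** *Let $\mathcal A\not\equiv0$ be a profile on $[0,1]$ with $\mathcal A(0)=0$ and a finite derivative $a=\mathcal A'(0)$. Put $b^2=\sup_x\mathcal A(x)/x$. The mean-centred maximum for the profile $T\mathcal A(s/T)$ converges in law to $b(\log Z+G)^\circ$. If $a<b^2$, then $Z$ is the additive martingale limit for the profile $as/b^2$. If $a=b^2$, then $Z$ is the derivative martingale limit of standard BBM.*

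### 1.4 The two examples of [15]

Let $h=H-\frac12$ and $\gamma=|h|$. The canonical kernel of fractional Brownian motion $B^H$ is $K(t,s)=t^hk(s/t)$, where
$$k(x)=c_Hx^{-h}\Big[(1-x)^h-h\int_x^1y^{h-1}(y-x)^hdy\Big],\qquad c_H^2=\frac{2H\,\Gamma(\frac32-H)}{\Gamma(H+\frac12)\Gamma(2-2H)}.\tag{1.1}$$
If $H>\frac12$, put $\kappa=c_H/2$ and $x_*=1$. If $H<\frac12$, put $\kappa=H/c_H$ and let $x_*$ be the unique solution in $(0,1)$ of $\int_x^1k^2=(1-x)k(x)^2$.

Let $-\alpha_1=-2.338\ldots$ be the largest zero of the Airy function, and put $\alpha=2^{-1/3}\alpha_1$. Define
$$v_H=\int_0^{x_*}k+(1-x_*)k(x_*),\qquad 
e_H(t)=\begin{cases}\alpha\, t^{H-1/6}\int_0^{x_*}k^{1/3}|k'|^{2/3},&\gamma<1/3,\\[2pt] 3^{-2/3}\alpha\kappa\, t^{H-1/6}\log t,&\gamma=1/3,\\[2pt] 0,&\gamma>1/3.\end{cases}$$
Finally let $Y_\gamma=Y[s^{-\gamma}]$. This variable is nondegenerate by Theorem 1.

**Theorem 4 (fractional Brownian motion).** *For every $H\in(0,1)\setminus\{\frac12\}$ there is a constant $C_H$ such that*
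$$\frac{M_t-v_Ht^{H+1/2}+e_H(t)}{\kappa\,t^{\max(2H-1,\,0)}}\longrightarrow Y_\gamma+C_H\qquad\text{in every }L^p,\ p<\infty .$$

In particular, $H$ and $1-H$ have the same fluctuation variable. For $H<1/6$, the difference $M_t-v_Ht^{H+1/2}$ itself converges.

The model of [12] uses the Mandelbrot–van Ness kernel instead. There the noise before time $0$ shifts all particles equally. The rest, divided by $t^h$, falls under Corollary 3 with $\mathcal A(x)\propto1-(1-x)^{2H}$.

**Theorem 5 (fractional Ornstein–Uhlenbeck process).** *Let the motion solve $d\xi=-\theta\xi\,dt+dB^H$, $\xi(0)=0$, with $\theta>0$, and let $\ell^2=\lim_t\operatorname{Var}\xi(t)$.*

* *If $H<3/4$, then $\sqrt t\,M_t^\circ/\ell$ converges in law to $L$.*
* *If $H=3/4$, it converges in law to $(\log Z(A)+G)^\circ$, where $A(s)=c_H^2\sqrt s/(8\theta^2\ell^2)$.*
* *If $H>3/4$, then $t^{2-2H}M_t^\circ\to(c_Hh/\theta)Y_h$ in every $L^p$, $p<\infty$.*

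### 1.5 Method and scope

We compare laws in the dispersive order. That the KPP equation preserves this order is the classical steepness principle [14, 8]. Černý, Drewitz and Oswald [9] used a version of it to prove tightness in a random environment.

Here it traps every limit law between two others, obtained by adding logistic noise of sizes $b$ and $b'>b$ at the leaves. The main new ingredient, Proposition 4.1, closes the gap. It says that the spread of the maximum is $1$-Lipschitz in the size of this noise, uniformly over all profiles and times.

That proposition uses binary branching, whereas [15] and several works cited above allow general offspring laws. In the general theorems the centring is the mean, and we do not study the extremal point process.

## 2. Comparison in the dispersive order

For a law on $\mathbb R$ we write $F$, $u=1-F$, $f$ and $Q$ for its distribution function, tail, density and quantile function. Let $\mathsf L_b$ and $\mathsf E_b$ be the laws of $bL$ and $b\mathcal E$.

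Let $S_T^A\mu$ be the law of $\max_{i\in\mathcal N_T}(X_i(T)+\eta_i)$, where the $\eta_i$ are independent with law $\mu$. Then $M(A,T)$ has law $S_T^A\delta_0$. With $A^r(s)=A(r+s)-A(r)$, the branching property gives
$$S_T^A=S_r^A\,S_{T-r}^{A^r}.\tag{2.1}$$

The number $|\mathcal N_\delta|$ is geometric with parameter $e^{-\delta/2}$. So if $A$ is a step function, $S_T^A$ is a finite composition of two kinds of maps.

* **Heat step:** $u\mapsto P_au$, convolution with the centred Gaussian density $\varphi_a$ of variance $a$.
* **Branching step** of duration $\delta$: $u\mapsto\phi(u)=u/(p+(1-p)u)$, where $p=e^{-\delta/2}$. This map is increasing and concave, and it subtracts $\delta/2$ from $\log(F/u)$.

The durations add up to $T$.

Suppose that $A_n\to A$ almost everywhere on $[0,T]$ and at $T$, and that $\mu_n\to\mu$ weakly. Conditioning on the tree shows that $S_T^{A_n}\mu_n\to S_T^A\mu$ weakly. Hence statements closed under weak limits need only be proved for step profiles.

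Write $\mu\preceq\nu$ if $Q_\nu-Q_\mu$ is nondecreasing. This is the dispersive order; see [20, §3.B]. We use the following elementary properties.

* It ignores translations and is closed under weak limits.
* $\delta_0\preceq\mu$ for every $\mu$, and $\mathsf L_b\preceq\mathsf L_{b'}$ for $b\le b'$.
* $\mu\preceq\nu$ if and only if, for every $c$, the function $F_\mu-F_\nu(\cdot+c)$ never takes a negative value to the right of a positive value.
* If $\mu\preceq\nu$, the distance between two independent samples is stochastically smaller under $\mu$ than under $\nu$.

For an integrable law define the *spread*
$$D(\mu)=\int Fu\,dx=\tfrac12\iint|Q(p)-Q(q)|\,dp\,dq .$$
If $\mu\preceq\nu$, then $\Delta=Q_{\nu^\circ}-Q_{\mu^\circ}$ is nondecreasing with mean zero. Therefore
$$\int_0^1|Q_{\nu^\circ}-Q_{\mu^\circ}|\le\iint|\Delta(p)-\Delta(q)|\,dp\,dq=2\big(D(\nu)-D(\mu)\big).\tag{2.2}$$

**Lemma 2.1.** *If $\mu\preceq\nu$, then $S_T^A\mu\preceq S_T^A\nu$.*

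*Proof.* We check the sign condition for $g=F_\mu-F_\nu(\cdot+c)$ under each step. A branching step does not change the sign of $g$ at any point. For a heat step, either $g$ has constant sign, or $(y-x_0)g(y)\ge0$ for some $x_0$ and all $y$. In the second case
$$e^{(x-x_0)^2/2a}P_ag(x)=\int g(y)\,e^{(x-x_0)(y-x_0)/a}\varphi_a(y-x_0)\,dy$$
is nondecreasing in $x$. ∎

**Lemma 2.2.** *For each $s\le T$, the law of $\sqrt{A(s)(s+2\mathcal E)}$ is $\preceq S_T^A\delta_0$.*

*Proof.* By (2.1) and Lemma 2.1, $S_s^A\delta_0\preceq S_T^A\delta_0$. So we may take $s=T$, and by scaling $A(T)=1$. By approximation we may assume $A<1$ on $[0,T)$, so that there are no ties.

We use the density argument of [10]. Let $N$ be standard normal with tail $\bar\Phi$. The maximum has density $f=\varphi_1g$, where
$$g(x)=\mathbb E\sum_{i\in\mathcal N_T}\mathbb P\big(X_j(T)\le x\ \ \forall j\ \big|\ X_i(T)=x,\ \text{tree}\big)\le e^{T/2}.$$
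The regression coefficients of the $X_j(T)$ on $X_i(T)$ are at most $1$, so $g$ is nondecreasing. Hence $g\bar\Phi\le u\le e^{T/2}\bar\Phi$.

Put $m=\varphi_1(x)/\bar\Phi(x)=\mathbb E[N\mid N>x]$. Jensen's inequality gives $e^{m^2}\le\mathbb E[e^{mN}\mid N>x]\le e^{m^2/2}/\bar\Phi(x)$. Therefore
$$f/u\le m\le\sqrt{-2\log\bar\Phi}\le\sqrt{T-2\log u}.$$
So $\sqrt{T-2\log u}$ is $1$-Lipschitz. This means that $Q(p)-\sqrt{T-2\log(1-p)}$ is nondecreasing, which is the claim. ∎

**Lemma 2.3.** *Let $b>0$ and $\mathsf E_b\preceq\mu$. Then the tail $u$ of $S_T^A\mu$ is positive, and $\log(1/u-1+e^{-T/2})$ is $1/b$-Lipschitz.*

*Proof.* For $0\le c<1$, consider the property that a density exists and satisfies $f\le b^{-1}u(1-cu)$. It is equivalent to $\log(1/u-c)$ being $1/b$-Lipschitz, and it is closed under weak limits. The hypothesis says that $\mu$ has this property with $c=0$.

A heat step preserves it by Jensen's inequality. For a branching step,
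$$1/\phi(u)-\tilde c=p\,(1/u-c),\qquad\text{where }1-\tilde c=p(1-c).$$
So after all the steps it holds with $1-c=e^{-T/2}$. ∎

## 3. The additive martingale and the proof of Theorem 1

Extend a profile on $[0,T]$ by the constant $A(T)$. Since $e^{-r/2}|\mathcal N_r|$ converges to a standard exponential variable,
$$Z(A)=e^{-A(T)/2-T/2}\sum_{i\in\mathcal N_T}\mathcal E_ie^{X_i(T)}$$
with independent exponential $\mathcal E_i$. Also $\mathbb P(L\le x)=\mathbb E\exp(-\mathcal Ee^{-x})$. Consequently, for $b>0$,
$$S_T^A\mathsf L_b\ \text{ is a translate of the law of }\ b\big(\log Z(A/b^2)+G\big).\tag{3.1}$$

**Lemma 3.1.** *(i) If $A(s)\le a+\beta s$ with $\beta<1$, then $\mathbb E|Z(A)-Z_r(A)|\le Ce^{-cr}$, where $C,c>0$ depend only on $a,\beta$. In particular $\mathbb EZ(A)=1$.*

*(ii) If $A(s)\le(1+s)/9$, then $\mathbb EZ(A)^2\le3$ and $\mathbb P(Z(A)\le y)\le Cy^c$, with universal $C,c>0$.*

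*Proof.* (i) We argue as in [3]. Choose $p\in(1,2]$ with $p\beta<1$. For integer $n$, Minkowski's inequality given the tree yields
$$\mathbb EZ_1(A^n)^p\le Ce^{p(p-1)(A(n+1)-A(n))/2}.$$
Given the history up to time $n$, the increment $Z_{n+1}-Z_n$ is a sum of independent centred variables. The von Bahr–Esseen inequality gives
$$\mathbb E|Z_{n+1}-Z_n|^p\le2e^{(p-1)(pA(n)-n)/2}\,\mathbb E|Z_1(A^n)-1|^p\le Ce^{(p-1)(pA(n+1)-n)/2}.$$
The right side decays exponentially, which proves (i).

(ii) Summing over pairs of particles according to their splitting time gives
$$\mathbb EZ(A)^2=\int_0^\infty e^{A(s)-s/2}ds\le3 .$$
In the same way $\mathbb EZ(A^r)^2\le3e^{r/9}$. So $\mathbb P(Z(A^r)\ge\frac12)\ge e^{-r/9}/12$ by the Paley–Zygmund inequality.

For $r\ge1$ we have $\mathbb P(|\mathcal N_r|\le e^{r/4})\le e^{-r/4}$, and a union bound gives $\mathbb P(\min_iX_i(r)<-r)\le e^{-r}$. Now write
$$Z(A)=\sum_{i\in\mathcal N_r}e^{X_i(r)-A(r)/2-r/2}Z^{(i)},$$
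where the $Z^{(i)}$ are independent copies of $Z(A^r)$. It follows that
$$\mathbb P\big(Z(A)<\tfrac12e^{-2r}\big)\le e^{-r/4}+e^{-r}+\exp(-e^{5r/36}/12)\le Ce^{-r/4}.\qquad∎$$

**Proof of Theorem 1.** By Lemma 2.2, for every $s\le T$,
$$\operatorname{Var}M\ge A(s)\operatorname{Var}\sqrt{s+2\mathcal E}\ge cA(s)/(1+s).$$

For the upper bound, let $b\ge0$ and $B=\max(b,3\rho)$. Lemma 2.1 gives $S_T^A\mathsf L_b\preceq S_T^A\mathsf L_B$. By Lemma 3.1(ii), $\log Z(A/B^2)+G$ has exponential tails with universal constants. Let $U,U'$ be independent with law $S_T^A\mathsf L_b$. Jensen's inequality and (3.1) give, for a universal $c>0$,
$$\mathbb Ee^{c|U^\circ|/B}\le\mathbb Ee^{c|U-U'|/B}\le2.\tag{3.2}$$
Taking $b=0$ proves the theorem. ∎

## 4. The Lipschitz estimate

**Proposition 4.1.** *For every profile $A$, every $T$, and all $0\le b\le b'$,*
$$D(S_T^A\mathsf L_{b'})\le D(S_T^A\mathsf L_b)+b'-b .$$

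Equality holds when $A=0$.

For fixed $T$, the maxima involved are bounded in $L^2$ when $A(T)$ and $b$ are bounded. By approximation it is therefore enough to prove $\partial_bD(S_T^A\mathsf L_b)\le1$ for a step profile and $b>0$. We do this with two invariants of the heat and branching steps.

**Lemma 4.2.** *Let $F$ be obtained from $\mathsf L_b$ by finitely many heat and branching steps. Then $w=\operatorname{artanh}\sqrt F$ is convex, and $w_x$ is positive and bounded.*

Transformed convexities preserved by the heat flow are studied in [13]. We give a direct proof.

*Proof.* Put $z=\log(F/u)$. We first note that $z_x>0$ and that each derivative of $z$ of positive order is bounded. Equivalently, $f>0$ and $|F^{(n)}|\le C_nFu$ for all $n\ge1$. This holds initially, because $z=x/b$. A branching step only shifts $z$. A heat step preserves the second formulation, with the same constants, by concavity of $F(1-F)$.

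We have
$$w_x=\frac{f}{2u\sqrt F}=\tfrac12\sqrt F\,z_x .$$
Hence $|w_x|+|w_{xx}|\le C\sqrt F=C\tanh w$. For $\mathsf L_b$, the function $w_x$ is increasing. A branching step multiplies $w_x$ by the positive increasing function $\sqrt{p/(1-(1-p)F)}$, so it preserves convexity.

Along the heat flow $2F_s=F_{xx}$, the substitution $F=\tanh^2w$ gives
$$2w_s=w_{xx}+\chi(w)w_x^2,\qquad\chi(w)=\coth w-3\tanh w .$$
Therefore $v=w_{xx}$ satisfies
$$2v_s=v_{xx}+2\chi w_xv_x+(2\chi v+5\chi'w_x^2)\,v+\chi''w_x^4 .$$
On $(0,\infty)$ we have $\chi''>0$, $|\chi|\le4\coth w$ and $|\chi'|\le4\coth^2w$. So $v$ is a bounded supersolution of a linear parabolic equation with bounded coefficients. By the maximum principle it stays nonnegative. ∎

Let $\dot u=\partial_bu$. This function is continuous and decays exponentially as $|x|\to\infty$, locally uniformly in $b$, since that is true for $\mathsf L_b$ and is preserved by both steps. Define
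$$I(x)=\int_x^\infty\dot u,\qquad\Psi(u)=-u\log u-(1-u)\log(1-u),\qquad J=I-\Psi(u).$$

**Lemma 4.3.** *In the setting of Lemma 4.2, $J/u$ is nonincreasing in $x$.*

*Proof.* Since $u$ is a decreasing bijection from $\mathbb R$ onto $(0,1)$, we can write $J=\mathsf J(u)$. Then $\mathsf J(0+)=0$ and
$$\mathsf J'(u)=\dot u/f-z.\tag{4.1}$$
For $\mathsf L_b$ we have $\dot u/f=x/b=z$, so $J=0$. We check that each step preserves the claim.

*Heat step.* Let $u_s=P_su_0$ for $0\le s\le a$, and let $w^{(s)}$ be the corresponding function from Lemma 4.2. Then $I_a=P_aI_0$, and
$$(\partial_s-\tfrac12\partial_x^2)\Psi(u_s)=\frac{f_s^2}{2u_sF_s}=2u_s\,(w^{(s)}_x)^2 .$$
Duhamel's formula gives
$$\frac{J_a}{u_a}=\frac{P_a\big(u_0\cdot J_0/u_0\big)}{P_au_0}-2\int_0^a\frac{P_{a-s}\big(u_s\,(w^{(s)}_x)^2\big)}{P_{a-s}u_s}\,ds .$$
A ratio $P_a(u\psi)(x)/P_au(x)$ is the mean of $\psi$ under the probability measure proportional to $u(y)e^{-y^2/2a}e^{xy/a}dy$. These measures increase stochastically with $x$, so the ratio inherits the monotonicity of $\psi$. The first term is thus nonincreasing by hypothesis, and each ratio in the integral is nondecreasing by Lemma 4.2.

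*Branching step.* The hypothesis says that $\mathsf J(u)/u$ is nondecreasing in $u$. In particular $\mathsf J(u)/u\le\mathsf J'(u)$. The step leaves $\dot u/f$ unchanged and subtracts $\delta/2$ from $z$. By (4.1), the new value of $J$ is $N(u)+\frac\delta2\phi(u)$, where
$$N(u)=\int_0^u\phi'\mathsf J'=\phi'(u)\mathsf J(u)-\int_0^u\phi''(y)\mathsf J(y)\,dy .$$
Since $\phi''\le0$ and $\mathsf J(y)\le y\,\mathsf J(u)/u$ for $y\le u$,
$$N(u)\le\frac{\mathsf J(u)}u\Big(u\phi'(u)-\int_0^uy\phi''(y)\,dy\Big)=\frac{\mathsf J(u)}u\,\phi(u)\le\mathsf J'(u)\phi(u).$$
Hence $(N/\phi)'=\phi'\,(\mathsf J'\phi-N)/\phi^2\ge0$, as required. ∎

**Proof of Proposition 4.1.** Lemma 4.3 gives $\mathsf J(u)\le u\,\mathsf J(1)$. Changing variables and integrating by parts,
$$\partial_bD=\int(1-2u)\dot u\,dx=\int_0^1(1-2u)(\mathsf J+\Psi)'\,du=-\mathsf J(1)+2\int_0^1\mathsf J+2\int_0^1\Psi\le2\int_0^1\Psi=1.\qquad∎$$

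## 5. Proof of Theorem 2

The hypothesis implies that the numbers $\rho_n$ are bounded. By Theorem 1, the variables $M_n^\circ$ have a uniformly bounded exponential moment. For (a) it is thus enough to identify their subsequential weak limits, which we call *limit points*.

Below, $r>0$ is a continuity point of $A$. Note that $(A_n^r,T_n-r)\to(A^r,b)$, with the same $b$. Let $\nu$ be a limit point. Passing to a further subsequence in (2.1), we find a limit point $\nu^r$ of the shifted sequence such that
$$\nu\ \text{ is a translate of }\ S_r^A\nu^r.\tag{5.1}$$

### Step 1: the lower bound

We claim that every limit point of every sequence with parameter $b$ satisfies $\mathsf L_b\preceq\nu$. This is trivial for $b=0$, so let $b>0$.

Choose $s_n\to\infty$ with $s_n\le T_n$ and $A_n(s_n)/s_n\to b^2$. Then
$$\sqrt{A_n(s_n)(s_n+2\mathcal E)}-\sqrt{A_n(s_n)s_n}\to b\mathcal E .$$
Lemma 2.2 gives $\mathsf E_b\preceq\nu$. For the same reason $\mathsf E_b\preceq\nu^r$. By (5.1) and Lemma 2.3, $\log(1/u_\nu-1+e^{-r/2})$ is $1/b$-Lipschitz. Letting $r\to\infty$ shows that $\log(F_\nu/u_\nu)$ is finite and $1/b$-Lipschitz, which proves the claim.

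Applying the claim to $\nu^r$, and using (5.1) and Lemma 2.1, we obtain
$$S_r^A\mathsf L_b\preceq\nu.\tag{5.2}$$

### Step 2: the upper bound

Fix $b'>b$. For some $a$ and some $\beta<1$, the profiles $A_n/b'^2$ (for large $n$) and $A/b'^2$ are bounded by $a+\beta s$. For each $r$, the variable $Z_r(A_n/b'^2)$ converges in law to $Z_r(A/b'^2)$. By Lemma 3.1(i), $Z(A_n/b'^2)$ therefore converges in law to $Z=Z(A/b'^2)$, and $\mathbb EZ=1$.

By (3.1) and (3.2), the variables $\log Z(A_n/b'^2)+G$ have uniformly exponential tails about their means. Since $Z$ is finite and not identically zero, these means are bounded. It follows that $Z>0$ almost surely and that
$$(S_{T_n}^{A_n}\mathsf L_{b'})^\circ\longrightarrow\text{the law of }b'(\log Z+G)^\circ,\quad\text{with all moments.}\tag{5.3}$$
The same argument, applied to the profiles $A(\cdot\wedge r)$, shows that $(S_r^A\mathsf L_{b'})^\circ$ has the same limit as $r\to\infty$.

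Lemma 2.1 and Proposition 4.1 now give
$$D(\nu)\le\lim_nD(S_{T_n}^{A_n}\mathsf L_{b'})=\lim_rD(S_r^A\mathsf L_{b'})\le\liminf_rD(S_r^A\mathsf L_b)+b'-b .$$

### Step 3: parts (a) and (b)

Let $b'\downarrow b$. Together with (5.2), this gives $D(S_r^A\mathsf L_b)\to D(\nu)$. By (2.2) and (5.2), $(S_r^A\mathsf L_b)^\circ\to\nu$. So the limit point is unique and is the law described in (a).

If $b>0$, then by (3.1), $(S_r^A\mathsf L_b)^\circ$ is the law of an independent sum $Y_r+bG$. The $Y_r$ are tight, and any limit point can serve as $Y$. If $b^2>\limsup A(s)/s$, the argument for (5.3) applies to $A(\cdot\wedge r)$ with $b'=b$ and gives the stated formula. This proves (b).

We record one consequence. By (2.1) and (a), both $M_n-\mathbb EM_n$ and $M_n-\mathbb EM(A_n^r,T_n-r)$ converge in law. Hence
$$\mathbb EM_n-\mathbb EM(A_n^r,T_n-r)\ \text{ converges as }n\to\infty.\tag{5.4}$$

### Step 4: part (c)

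**Lemma 5.1.** *There is a universal function $\omega$, with $\omega(\varepsilon)\to0$ as $\varepsilon\to0$, with the following property. If $A(s)\le\varepsilon^2s$, if $M^{(1)},\dots,M^{(m)}$ are independent copies of $M(A,T)$, and if $x_1,\dots,x_m\in\mathbb R$, then $U=\max_i(x_i+M^{(i)})$ satisfies $\operatorname{Var}(\arctan U)\le\omega(\varepsilon)$.*

*Proof.* Fix $\eta\in(0,\frac12)$. Let $u_*$ and $Q_*$ be the tail and quantile function of $\log Z(A/9\varepsilon^2)+G$. By Lemma 3.1,
$$c\min(1,e^{-x})\le u_*(x)\le e^{-x},$$
and $u_*(x)\to1$ as $x\to-\infty$, uniformly in the profile. Hence $|Q_*(1-p)-\log(1/p)|\le C_\eta$ for $0<p\le1-\eta$.

Put $\delta=\eta/\log(1/\eta)$ and $y=3\varepsilon(\log(1/\delta)+2C_\eta)$. Let $u$ and $Q$ refer to $M(A,T)$. Since $S_T^A\delta_0\preceq S_T^A\mathsf L_{3\varepsilon}$, we have $Q(1-\delta p)-Q(1-p)\le y$ for the same range of $p$. Thus
$$u(x)\le1-\eta\quad\Longrightarrow\quad u(x+y)\le\delta u(x).$$

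Take $x=Q_U(\eta)$. Then $\prod_i(1-u(x-x_i))\ge\eta$. So each $u(x-x_i)$ is at most $1-\eta$, and their sum is at most $\log(1/\eta)$. It follows that $\mathbb P(U>x+y)\le\eta$. Also $\mathbb P(U<x)\le\eta$. Therefore $\operatorname{Var}(\arctan U)\le y^2+2\pi^2\eta$. Now optimise over $\eta$. ∎

Let $(\mathcal F_s)$ be the filtration of the BBM, put $V_n=\arctan M_n^\circ$, and fix $\varepsilon>0$. Let $r_n$ maximise the continuous function $A_n(s)-\varepsilon^2s$ on $[0,T_n]$. Then $A_n^{r_n}(s)\le\varepsilon^2s$. Since $b=0$, there is $R>0$ such that $r_n\le R$ for large $n$. By Lemma 5.1,
$$\mathbb E\operatorname{Var}(V_n\mid\mathcal F_R)\le\mathbb E\operatorname{Var}(V_n\mid\mathcal F_{r_n})\le\omega(\varepsilon).$$

On the other hand,
$$M_n^\circ=\max_{i\in\mathcal N_R}\Big(\int_0^R\sigma_n\,dW_i+U_{n,i}\Big)-d_n .$$
Here the $U_{n,i}$ are independent copies of $M(A_n^R,T_n-R)^\circ$, independent of $\mathcal F_R$, and they converge in law by (a). The constants $d_n$ converge by (5.4), and the integrals converge in probability. So $\mathbb E[V_n\mid\mathcal F_R]$ converges in $L^2$.

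Since $\varepsilon$ was arbitrary, $(V_n)$ is Cauchy in $L^2$. The uniform exponential moment then gives convergence of $M_n^\circ$ in every $L^p$. Interlacing two sequences shows that the limit depends only on $\sigma$ and the BBM. This completes the proof of Theorem 2. ∎

**Proof of Corollary 3.** We have $T\mathcal A(s/T)\to as$, and $\sup_{x\ge r/T}\mathcal A(x)/x\to b^2$ for each $r$. If $a<b^2$, apply Theorem 2(b). If $a=b^2$, then standard BBM multiplied by $b$ has the same pair $(A,b)$. So the limit is the law found in [8, 16]. ∎

## 6. Fractional Brownian motion

### 6.1 The kernel

Differentiating (1.1) gives
$$\partial_tK(t,s)=c_Hh\,(t/s)^h(t-s)^{h-1},\qquad hk-xk'=c_Hh\,x^{-h}(1-x)^{h-1}.\tag{6.1}$$
Consequently
$$(x^{-h}k)'=-c_Hh\,x^{-2h-1}(1-x)^{h-1},\qquad(x^{1-h}k')'=c_Hh(h-x)\,x^{-2h-1}(1-x)^{h-2}.\tag{6.2}$$
Integrating the first identity term by term gives $k(x)=x^{-h}p(x)+Cx^h$, with $p$ analytic near $0$ and $p(0)=c_H/2$. For $h<0$ we have $C=\lim_{x\to0}x^{-h}k(x)=H/c_H$; see [15, §6]. So in both cases
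$$k(x)=\kappa x^{-\gamma}\big(1+O(x^{2\gamma})\big)\qquad(x\to0),\tag{6.3}$$
and this expansion may be differentiated.

*If $h>0$*, then (1.1) gives $k\le c_Hx^{-h}(1-x)^h$, so $k'<0$ by (6.1). Since $k(1)=0$, (6.2) shows that near $1$ the function $k$ is $(1-x)^h$ times a positive analytic function.

*If $h<0$*, then $k$ is positive and tends to infinity at both ends. By (6.2), $x^{1-h}k'$ is strictly increasing. So for some $x_0$ we have $k'<0$ on $(0,x_0)$ and $k'>0$ on $(x_0,1)$. The function $\int_x^1k^2-(1-x)k(x)^2$ increases strictly from $-\infty$ on $(0,x_0)$ and is positive on $[x_0,1)$. Thus $x_*$ exists, is unique, and is less than $x_0$. On $[x_*,1)$ the function $k^2-k(x_*)^2$ is first negative and then positive. Hence
$$\int_{x_*}^xk^2\le(x-x_*)k(x_*)^2\quad\text{for }x_*\le x\le1,\ \text{ with equality at }x=1.\tag{6.4}$$

In both cases, with $d=\min(x,1-x)$,
$$-k'\asymp k/d,\qquad|k''|\le Ck/d^2\qquad\text{on }(0,x_*).\tag{6.5}$$

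Put $a_t=\kappa t^{h+\gamma}=\kappa t^{\max(2H-1,0)}$ and $\sigma_t(s)=K(t,s)/a_t$. By (6.3), $\sigma_t\to s^{-\gamma}$ in $L^2_{\rm loc}$, and $\int_0^s\sigma_t^2\le Cs^{1-2\gamma}$ for $s\le t$. So Theorem 2(c) applies and gives
$$M_t^\circ/a_t\to Y_\gamma\quad\text{in every }L^p.\tag{6.6}$$
It remains to compute $\mathbb EM_t$.

### 6.2 One block

Let $\sigma\in C^2[0,T]$ with $\sigma>0$ and $\sigma'<0$. Put
$$A(s)=\int_0^s\sigma^2,\qquad g=\int_0^T\big(\sigma-\alpha\sigma^{1/3}|\sigma'|^{2/3}\big).$$

For the lower bound we use a result of Maillard and Zeitouni [17, Proposition 3.1]. Let $\Xi(c_0)$ be the class of positive decreasing $\varsigma\in C^2[0,1]$ with
$$\varsigma(0)+1/\varsigma(1)<c_0,\qquad|\varsigma''|<c_0,\qquad|\varsigma'|>1/c_0 .$$
There are $c,T_0>0$, depending only on $c_0$, such that if $\sigma(s)=\varsigma(s/T)$ with $\varsigma\in\Xi(c_0)$ and $T\ge T_0$, then
$$\mathbb P\big(M(A,T)\ge g-\varsigma(1)\log T\big)\ge c .$$
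Combine this with Theorem 1, and use $\mathbb EM\ge0$ for $T<T_0$. By scaling, whenever $\sigma(T\,\cdot)/\sigma(0)\in\Xi(c_0)$,
$$\mathbb EM(A,T)\ge g-C(c_0)\,\sigma(0)\log(2+T).\tag{6.7}$$

We need the upper bound in a form that can be iterated.

**Lemma 6.1.** *The tail of $S_T^A\mathsf E_{\sigma(T)}$ at $g+y$ is at most $C(1+\sqrt T)e^{-y/\sigma(0)}$, with $C$ universal.*

*Proof.* Let $u(s,\cdot)$ be the tail of $S_{T-s}^{A^s}\mathsf E_{\sigma(T)}$. It solves the KPP equation
$$-\partial_su=\tfrac12\sigma^2u_{xx}+\tfrac12u(1-u).$$
Put
$$q=(1/\sigma)',\quad\lambda=\alpha|\sigma'/\sigma|^{2/3},\quad g(s)=\int_s^T\sigma(1-\lambda),\quad U(s,y)=e^{y/\sigma(s)}u(s,g(s)+y).$$
Then $g(0)=g$, and a direct computation gives
$$-U_s\le\tfrac12\sigma^2U_{yy}-\sigma\lambda U_y+(\lambda-qy)U.\tag{6.8}$$

Clearly $U\le1$ for $y\le0$. The first moment bound
$$u(s,x)\le\exp\Big(\frac{T-s}2+\frac{A(T)-A(s)}{2\sigma(T)^2}-\frac x{\sigma(T)}\Big)$$
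gives $\log U\le(T-s)(C_\sigma-y\min q)$ for $y\ge0$. So $V=(U-1)^+$ is supported in a fixed interval $[0,y_0]$ and tends to $0$ uniformly as $s\to T$.

Multiply (6.8) by $V$ and integrate. With norms in $L^2(0,\infty)$,
$$-\tfrac12\tfrac d{ds}\|V\|^2\le-\tfrac12\sigma^2\|V_y\|^2+\int(\lambda-qy)V^2+\int(\lambda-qy)V .$$
The lowest Dirichlet eigenvalue of $-\frac12\sigma^2\partial_y^2+qy$ on $(0,\infty)$ is $\alpha_1(\sigma^2q^2/2)^{1/3}=\lambda$. So the first two terms have a nonpositive sum. The last term is at most
$$\|(\lambda-qy)^+\|\,\|V\|=(\alpha^3|\sigma'|/3)^{1/2}\|V\|.$$
Hence $\|V(0,\cdot)\|\le C\int_0^T|\sigma'|^{1/2}\le C\sqrt{T\sigma(0)}$.

Since $u$ is nonincreasing, $U(0,y')\ge U(0,y)/e$ for $y'\in[y-\sigma(0),y]$. Therefore $U(0,y)\le e(1+C\sqrt T)$. ∎

### 6.3 Proof of Theorem 4

We use geometric time blocks, as Xie [21] does for a power profile. Let $\tau=t-1$ if $h>0$, and $\tau=x_*t$ if $h<0$. Let $m_t(r)$ be the expected maximum of $\int_r^t\sigma_t\,dW_i$ over the descendants of one particle alive at time $r$. Put
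$$g_t(r)=\int_r^\tau\big(\sigma_t-\alpha\sigma_t^{1/3}|\sigma_t'|^{2/3}\big)+\sigma_t(\tau)(t-\tau).$$
We claim that for $r\ge1$,
$$\limsup_{t\to\infty}|m_t(r)-g_t(r)|\le Cr^{-\gamma}\log(2+r).\tag{6.9}$$

*The blocks.* If $h<0$, cut $[r,\tau]$ into blocks $[a,a']$ with $a'/a\in[2,4]$. If $h>0$, cut $[r,t/2]$ in this way, and cut $[t/2,\tau]$ into blocks with $(t-a)/(t-a')\in[2,4]$. By (6.5), the rescaled restrictions of $\sigma_t$ to these blocks lie in one class $\Xi(c_0)$.

Add $[\tau,t]$ as a last block. Since $\sigma_t(s)\le Cs^{-\gamma}$ for $s\le\tau$,
$$\sum_{\text{blocks}}\sigma_t(a)\log(2+a'-a)\le Cr^{-\gamma}\log(2+r)+Ct^{-\gamma}\log^2t.\tag{6.10}$$

*The last block.* Put $\Delta=t-\tau$ and $\bar\sigma=\sigma_t(\tau)$, and let $M'$ be the maximum over this block started from one particle. The total variance is at most $\bar\sigma^2\Delta$. So a first moment bound gives
$$\mathbb P(M'>\bar\sigma\Delta+y)\le e^{-y/\bar\sigma}.\tag{6.11}$$
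We also have $\mathbb EM'\ge\bar\sigma(\Delta-C\log(2+\Delta))$. For $h>0$ this is trivial, because $\Delta=1$. For $h<0$, (6.4) and Slepian's inequality show that $M'$ stochastically dominates $\bar\sigma$ times the maximum of standard BBM at time $\Delta$. The bound then follows from [8] and Theorem 1.

*Lower bound in (6.9).* At the end of each block keep only the best particle. This shows that $m_t(r)$ is at least the sum of the expected maxima of the blocks. Apply (6.7), the bound on $\mathbb EM'$, and (6.10).

*Upper bound in (6.9).* By (6.11), $M'$ is stochastically smaller than $\bar\sigma\Delta+\bar\sigma\mathcal E$. The maps $S$ preserve stochastic order and commute with translations. So by Lemma 6.1, passing backwards through a block $[a,a']$ turns a stochastic upper bound $m+\sigma_t(a')\mathcal E$ into
$$m+g_t(a)-g_t(a')+C\sigma_t(a)\log(2+a'-a)+\sigma_t(a)\mathcal E .$$
Iterate, take expectations and use (6.10). This proves (6.9).

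Now write
$$m_t(0)-g_t(1)=\big[m_t(0)-m_t(r)\big]-\big[g_t(1)-g_t(r)\big]+\big[m_t(r)-g_t(r)\big].$$
As $t\to\infty$, the first bracket converges by (5.4) and the second by (6.3). By (6.9), the third is as small as we wish for large $r$. Hence $\mathbb EM_t/a_t-g_t(1)$ converges to a finite limit.

Finally, substitute $s=tx$ in $g_t(1)$:
$$a_tg_t(1)=v_Ht^{H+1/2}-t^{h+1}\int_0^{1/t}k-\alpha t^{h+1/3}\int_{1/t}^{x_*}k^{1/3}|k'|^{2/3}+o(a_t).$$
The error term arises only for $h>0$, where replacing $\tau/t$ by $1$ costs $O(1)$. By (6.3), $t^{h+1}\int_0^{1/t}k\sim a_t/(1-\gamma)$, and
$$k^{1/3}|k'|^{2/3}=\kappa\gamma^{2/3}x^{-\gamma-2/3}\big(1+O(x^{2\gamma})\big).$$
In each of the three cases in the definition of $e_H$, it follows that
$$\alpha t^{h+1/3}\int_{1/t}^{x_*}k^{1/3}|k'|^{2/3}=e_H(t)+(\mathrm{const}+o(1))\,a_t .$$
Therefore $\mathbb EM_t=v_Ht^{H+1/2}-e_H(t)+(C_H+o(1))a_t$. With (6.6), this proves Theorem 4. ∎

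## 7. Proof of Theorem 5

Let $K$ be the kernel of $B^H$. The fractional Ornstein–Uhlenbeck process has kernel
$$K^\theta(t,s)=K(t,s)-\theta\int_s^te^{-\theta(t-y)}K(y,s)\,dy .$$
Put $A_t(s)=\int_0^sK^\theta(t,r)^2dr$. Then $A_t(t)\to\ell^2\in(0,\infty)$; see [15, §6].

Fix $\varepsilon\in(0,1)$ and put $m=(1-\varepsilon/2)t$. Since $\partial_tK^\theta=\partial_tK-\theta K^\theta$, for $s\le(1-\varepsilon)t$ we have
$$K^\theta(t,s)=e^{-\theta(t-m)}K^\theta(m,s)+\int_m^te^{-\theta(t-y)}\partial_yK(y,s)\,dy .$$
The first term has $L^2(ds)$ norm $O(e^{-\theta\varepsilon t/2})$. By (6.1), the second equals
$$(1+o(1))\,\frac{c_Hh}\theta\,(t/s)^h(t-s)^{h-1},$$
uniformly in $s\le(1-\varepsilon)t$. Hence
$$t^{1-2h}K^\theta(t,\cdot)\to\frac{c_Hh}\theta s^{-h}\ \text{ in }L^2_{\rm loc},\qquad\frac{A_t(s)}s\le C_\varepsilon t^{4h-2}s^{-2h}\ \text{ for }1\le s\le(1-\varepsilon)t.\tag{7.1}$$
On the remaining interval,
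$$\frac{\ell^2+o(1)}t\le\sup_{(1-\varepsilon)t\le s\le t}\frac{A_t(s)}s\le\frac{\ell^2+o(1)}{(1-\varepsilon)t}.\tag{7.2}$$

*The case $h\le1/4$.* Since $\varepsilon$ is arbitrary, (7.1) and (7.2) show that $(tA_t/\ell^2,t)\to(A,1)$. Here $A=0$ if $h<1/4$, and $A(s)=c_H^2\sqrt s/(8\theta^2\ell^2)$ if $h=1/4$. Theorem 2(b) gives the limit $(\log Z(A)+G)^\circ$. When $A=0$, the variable $Z(A)$ is exponential, so the limit is logistic.

*The case $h>1/4$.* Multiply the kernel by $t^{1-2h}=t^{2-2H}$. The bound in (7.1) becomes $C_\varepsilon s^{-2h}$, and the upper bound in (7.2) becomes $O(t^{1-4h})$. So $b=0$, and Theorem 2(c) gives the limit $(c_Hh/\theta)Y_h$. ∎
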